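\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[text={425pt,650pt},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Hb}{\overline H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\bad}{\mathsf b}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The rate of nonconvex homogenization]{The rate of stochastic homogenization of nonconvex Hamilton-Jacobi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

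\begin{abstract}
We prove an error estimate for the homogenization of Hamilton-Jacobi equations with an arbitrary coercive Lipschitz Hamiltonian, in every dimension, for a class of i.i.d.\ potentials which includes the uniform distribution. The error is at most a negative power of $\log\log\log(1/\ep)$. In dimensions two and higher, this uniform rate is optimal up to the exponent. Away from the flat pieces of the effective Hamiltonian, a single logarithm suffices.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and overview}
This paper concerns the speed at which solutions of
\begin{equation}\label{e.pde}
u^\ep_t+H(Du^\ep)+V\left(\frac x\ep\right)=0\quad\text{in }\R^d\times(0,\infty)
\end{equation}
approach those of an effective equation
\begin{equation}\label{e.hom}
u_t+\Hb(Du)=0\quad\text{in }\R^d\times(0,\infty).
\end{equation}
The dimension is arbitrary and $V$ is a random checkerboard with independent weights. Nothing is assumed about the shape of $H$ beyond coercivity and Lipschitz continuity. We show that the error is bounded by a negative power of $\log\log\log(1/\ep)$, and that for $d\ge2$ the triple logarithm really occurs.

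\smallskip

For convex $H$, homogenization in stationary ergodic media goes back to Souganidis~\cite{S} and Rezakhanlou and Tarver~\cite{RT}. Armstrong, Cardaliaguet and Souganidis~\cite{ACS} obtained an algebraic rate for level-set convex $H$ under a finite range of dependence. They also found that a lower bound on the probability of near-maximal values of the potential is needed, since otherwise convergence on the flat spot of $\Hb$ can be arbitrarily slow. In periodic media the rate is algebraic whether or not $H$ is convex~\cite{CDI}.

\smallskip

Without convexity, Armstrong, Tran and Yu proved qualitative homogenization of~\eqref{e.pde} for a double-well Hamiltonian~\cite{ATY1} and, when $d=1$, for every coercive $H$~\cite{ATY2}. Extensions were given by Gao~\cite{G1,G2} and by Qian, Tran and Yu~\cite{QTY}. Ziliotto~\cite{Z} showed that ergodicity is not enough when $d=2$, and Feldman and Souganidis~\cite{FS} traced this failure to saddle points of $H$. Under a finite range of dependence, quantitative methods cover positively homogeneous Hamiltonians (Armstrong and Cardaliaguet~\cite{AC}), those with strictly star-shaped sublevel sets~\cite{FS}, and those which are monotone in a fixed direction (Davini, Saona and Ziliotto~\cite{DSZ}). Each of these hypotheses forces information to travel one way, which makes martingale estimates available. To our knowledge, no error estimate was known for a general $H$ in a random medium. Our results give one, and show that the algebraic rates of these works do not extend uniformly to the general case.

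\smallskip

The slow rate has the following cause. At each length scale $L$ the medium looks homogeneous, with a Hamiltonian $\Hb_L$. As $L$ grows, rare configurations of $V$ appear which fill the wells in the graph of $\Hb_L$ and cut off its bumps. However, one well can protect another. The protected well is filled only after its protector is gone, and this roughly squares the logarithm of the scale required. A chain of $N$ wells therefore survives up to the scale $\exp\exp\exp(cN)$. To prove that nothing worse can happen, we show that wells are not recreated and then remove them by induction. Induction on the bumps of the Hamiltonian was also the strategy of~\cite{ATY2}, and the role of rare seeds is reminiscent of bootstrap percolation~\cite{AL}.

\subsection{Precise statement of the main results}
Fix $d\ge1$ and $\Lambda\ge1$. We write $B_r(x)$ for the closed ball and $B_r:=B_r(0)$. Assume that
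\begin{equation}\label{e.H}
|H(p)-H(q)|\le\Lambda|p-q|,\qquad H(p)\ge\Lambda^{-1}|p|-\Lambda,\qquad H(0)\le\Lambda .
\end{equation}
Solutions with Lipschitz data see $H$ only on a bounded set, so every coercive, locally Lipschitz Hamiltonian reduces to this case.

Let $\varphi\ge0$ be continuous and supported in $B_\Lambda$, with $\sum_{z\in\Z^d}\varphi(\cdot-z)\equiv1$. Let $\{\xi_z\}_{z\in\Z^d}$ be independent standard Gaussians. The potential is
\begin{equation}\label{e.V}
V(x)=\sum_{z\in\Z^d}F(\xi_z)\varphi(x-z),\quad\text{$F$ nondecreasing, $\Lambda$-Lipschitz, $|F|\le\Lambda$.}
\end{equation}
With $V_-:=\inf F$ and $V_+:=\sup F$, we assume as in~\cite{ACS} that the extremes are not too rare:
\begin{equation}\label{e.tail}
\P\left[F(\xi_0)\ge V_+-s\right]\ge s^\Lambda,\quad \P\left[F(\xi_0)\le V_-+s\right]\ge s^\Lambda\quad\text{for }0<s\le\tfrac12 .
\end{equation}
For suitable $\Lambda$, this covers i.i.d.\ weights whose law is supported on a bounded interval and has a density bounded below there.

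Equations are understood in the viscosity sense. For Lipschitz $g$, we denote by $u^\ep(\cdot,\cdot,g)$ and $u(\cdot,\cdot,g)$ the Lipschitz solutions of~\eqref{e.pde} and~\eqref{e.hom} with initial data $g$. The constants $C,c>0$, and the thresholds implicit in the words ``large'' and ``small'', depend only on $d$ and $\Lambda$.

\begin{theorem}\label{t.main}
Assume \eqref{e.H}--\eqref{e.tail}. There is a deterministic, Lipschitz and coercive $\Hb$ with the following property. For every small $\ep_1>0$, with probability at least $1-\exp(-|\log\ep_1|^{1/5})$,
\[
\sup_{B_1\times[0,1]}|u^\ep(\cdot,\cdot,g)-u(\cdot,\cdot,g)|\le C\left(\log\log\log\frac1\ep\right)^{-\frac1{2d}}
\]
for all $\ep\le\ep_1$ and all $\Lambda$-Lipschitz $g$.
\end{theorem}

The rate improves at slopes near which $\Hb$ is not flat.

\begin{theorem}\label{t.regular}
Assume \eqref{e.H}--\eqref{e.tail}. Let $g(x)=p\cdot x$ with $|p|\le\Lambda$, and let $\ep$ be small. If $r\le1$ and $\osc_{B_r(p)}\Hb\ge C|\log\ep|^{-1/4}$, then
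\[
\P\left[|u^\ep(0,1,g)-u(0,1,g)|>Cr\right]\le\exp(-|\log\ep|^{1/5}).
\]
In particular, the error is $O(|\log\ep|^{-1/4})$ at every point of differentiability of $\Hb$ at which $D\Hb(p)\ne0$.
\end{theorem}

Theorem~\ref{t.main} cannot be improved, except in the exponent.

\begin{theorem}\label{t.sharp}
For every $d\ge2$ there is $\Lambda$ such that, for every small $\ep$, there exist $H,V$ satisfying \eqref{e.H}--\eqref{e.tail} and $p\in B_2$ for which, with $g(x)=p\cdot x$,
\[
\P\left[|u^\ep(0,1,g)-u(0,1,g)|\ge c\left(\log\log\log\frac1\ep\right)^{-1}\right]\ge\frac12 .
\]
\end{theorem}

The pair $(H,V)$ in Theorem~\ref{t.sharp} depends on $\ep$, so optimality refers to estimates whose constants depend only on $d$ and $\Lambda$. We do not determine the best exponent, and we do not treat two-valued weights, which are excluded by~\eqref{e.V}.

\smallskip

Two structural facts drive the proofs.

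\smallskip

\noindent$\bullet$ \emph{Oscillations do not grow.} Up to a small error, the oscillation of $\Hb_L$ on a convex set is nonincreasing in $L$ (Lemma~\ref{l.osc}).

\smallskip

\noindent$\bullet$ \emph{Convex walls decide which wells are filled.} For every compact convex $K$,
\begin{equation}\label{e.wall}
\min_K\Hb\ge\min\Big\{\min_{\partial K}\Hb,\ \min_KH+V_+\Big\}.
\end{equation}
This is a counterpart in all dimensions of the flat pieces computed in~\cite{ATY2}. Conversely, wells which cannot be eliminated by repeated use of such walls survive at all scales (Section~\ref{s.induction}).

\section{Preliminaries}

Most of the work is done with the unscaled equation
\begin{equation}\label{e.unit}
U_t+H(DU)+V(x)=0 .
\end{equation}

\begin{definition}
Let $U_p$ solve~\eqref{e.unit} with $U_p(x,0)=p\cdot x$. For $L>0$, set
\[
h_L(p,x):=\frac{p\cdot x-U_p(x,L)}L\qquad\text{and}\qquad\Hb_L(p):=\E\left[h_L(p,0)\right].
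\]
\end{definition}

Thus $u^\ep(0,1,g)=-h_{1/\ep}(p,0)$ for $g(x)=p\cdot x$. In the appendix we deduce Theorem~\ref{t.main} from the following statement.

\begin{theorem}\label{t.mean}
The limit $\Hb:=\lim_{L\to\infty}\Hb_L$ exists and, for large $L$,
\[
\max_{B_\Lambda}|\Hb_L-\Hb|\le C(\log\log\log L)^{-\frac1{2d}} .
\]
\end{theorem}

The assumptions persist when $\Lambda$ is increased, so it is enough to prove convergence on $B_\Lambda$. Choose $\mu_0\le C$ with $|H|+\Lambda\le\mu_0$ on $B_\Lambda$. Then choose integers $\Lambda+2\le R_1<R_2\le C$ such that the cubes $\cQ_i:=[-R_i,R_i]^d$ satisfy
\begin{equation}\label{e.cubes}
H+V_-\ge\mu_0+2\ \text{ within distance $1$ of }\partial\cQ_1,\qquad
\min_{\partial\cQ_2}H+V_-\ge\max_{\cQ_1}H+V_++1 .
\end{equation}
From now on all slopes lie in $\cQ_2$ and all levels $\mu$ satisfy $|\mu|\le C$.

We use the comparison principle, finite propagation speed $\Lambda$, and the Lipschitz bound which comes from coercivity (see~\cite{T}). They imply that $h_L(p,x)$ is continuous in $L$, depends only on the restriction of $V$ to $B_{\Lambda L}(x)$, and is nondecreasing and $1$-Lipschitz in $V$ for the supremum norm. Moreover,
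\begin{gather}
H(p)+\min_{B_{\Lambda L}(x)}V\le h_L(p,x)\le H(p)+\max_{B_{\Lambda L}(x)}V,\label{e.bounds}\\
|h_L(p,x)-h_L(q,y)|\le\Lambda|p-q|+C|x-y|/L,\label{e.lip}
\end{gather}
and every Lipschitz solution $U$ of~\eqref{e.unit} satisfies, for $0<\tau\le t$,
\begin{equation}\label{e.step}
U(x,t)\le\max_{y\in B_{\Lambda\tau}(x)}\left[U(y,t-\tau)-q\cdot(y-x)\right]-\tau h_\tau(q,x).
\end{equation}
These properties, and the assumptions on $V$, are preserved by the \emph{reflection}
\[
(U,\,H(p),\,V)\longmapsto(-U,\,-H(-p),\,-V),
\]
which replaces $h_L(p,x)$ by $-h_L(-p,x)$. Coercivity will be used again only through~\eqref{e.cubes}. Hence each one-sided statement below has a reflected version.

The next lemma is proved in the appendix. Set $\gamma_L:=(\log L)^{-1/4}$.

\begin{lemma}\label{l.conc}
For large $L$ and all $s>0$,
\begin{equation}\label{e.conc}
\P\left[|h_L(p,0)-\Hb_L(p)|>s\right]\le C\exp\big(-cs\sqrt{\log L}\,\big).
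\end{equation}
Moreover,
\begin{equation}\label{e.conc2}
\P\Big[\max_{p\in\cQ_2,\,x\in B_L}|h_L(p,x)-\Hb_L(p)|>\gamma_L\Big]\le\pi_L:=\exp\big(-c(\log L)^{1/4}\big).
\end{equation}
\end{lemma}

In particular, if $h_L(p,0)\le\mu$ with probability at least $\frac12$, then $\Hb_L(p)\le\mu+\gamma_L$.

\begin{lemma}[Barriers]\label{l.barrier}
Let $x_0\in\R^d$, $T>0$ and $0<\tau_0\le\tau_1$.

{\rm(i)} Let $U$ solve~\eqref{e.unit} and let $\Psi$ be continuous on the cone $\mathcal C:=\{(x,t):0\le t\le T,\ |x-x_0|\le\Lambda(T-t)\}$. Suppose that for each $(x,t)\in\mathcal C$ with $t\ge\tau_1$ there are $\tau\in[\tau_0,\tau_1]$ and $q$ such that
\[
\Psi(y,t-\tau)\le\Psi(x,t)+q\cdot(y-x)+\tau h_\tau(q,x)\quad\text{for }y\in B_{\Lambda\tau}(x).
\]
Then $(U-\Psi)(x_0,T)\le\max_{\mathcal C\cap\{t\le\tau_1\}}(U-\Psi)$.

{\rm(ii)} Let $\psi\in C(\R^d)$ satisfy $\psi(y)-\psi(x_0)\ge p\cdot(y-x_0)-A$ on $B_{\Lambda T}(x_0)$. Suppose that for each $x\in B_{\Lambda T}(x_0)$ there are $\tau\in[\tau_0,\tau_1]$ and $q$ such that
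\[
\psi(y)\le\psi(x)+q\cdot(y-x)+\tau\left(h_\tau(q,x)-\mu\right)\quad\text{for }y\in B_{\Lambda\tau}(x).
\]
Then $h_T(p,x_0)\ge\mu-(A+C\tau_1)/T$.
\end{lemma}

\begin{proof}
By~\eqref{e.step}, $(U-\Psi)(x,t)\le(U-\Psi)(y,t-\tau)$ for some $y\in B_{\Lambda\tau}(x)$. Starting from $(x_0,T)$, finitely many such steps lead to $\mathcal C\cap\{t\le\tau_1\}$. This proves (i). For (ii), take $U=U_p$ and $\Psi=\psi-\mu t$, and use $|U_p(x,t)-p\cdot x|\le Ct$.
\end{proof}

The choice $\psi(x)=p\cdot x$ gives
\begin{equation}\label{e.two}
\min_{B_{\Lambda T}(x_0)}h_\tau(p,\cdot)-\frac{C\tau}T\le h_T(p,x_0)\le\max_{B_{\Lambda T}(x_0)}h_\tau(p,\cdot)+\frac{C\tau}T .
\end{equation}

\section{Subsolutions near a defect}

Suppose that the slope $p$ is unusable in a small region, while another slope $q$ is usable there. We construct a barrier with slope $q$ in that region and slope $p$ far away. A subsolution may change its slope gradually along a segment. It may also jump into the convex hull of slopes already reached, because a maximum of subsolutions is a subsolution.

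\begin{definition}
Let $p\in P\subseteq\cQ_2$. A \emph{chain} of length $J$ in $P$ from $p$ to $q$ is a sequence of segments $[q_j',q_j]\subseteq P$, $1\le j\le J$, possibly degenerate, such that $q_J=q$ and, with $q_0:=p$,
\[
q_j'\in\conv\{q_0,\dots,q_{j-1}\}\quad\text{for }1\le j\le J.
\]
\end{definition}

\begin{lemma}\label{l.gadget}
Given such a chain, a small $\rho>0$ and $L>0$, there is $\psi\in C(\R^d)$ with $|\psi(x)-p\cdot x|\le C(4/\rho)^{J+1}L$ and the following property. For every $x$ there is $q_x\in P$, equal to $q$ if $|x|\le10\Lambda L$, such that
\begin{equation}\label{e.gadget}
\psi(y)\ge\psi(x)+q_x\cdot(y-x)-C\rho L\quad\text{for }y\in B_{\Lambda L}(x).
\end{equation}
\end{lemma}

\begin{proof}
Fix smooth functions $\chi:\R^d\to[0,1]$ and $\sigma:\R\to[-2,2]$ such that $\chi=1$ on $B_1$, $\chi=0$ outside $B_2$, $\sigma(s)=s$ on $[-1,1]$, $0\le\sigma'\le1$ and $\sigma''$ is bounded. Write $q_j-q_j'=|q_j-q_j'|e_j$ with $|e_j|=1$, and let $r_j:=(4/\rho)^{J-j}L/\rho$. Set $\phi_0(x):=p\cdot x$ and, for $1\le j\le J$,
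\[
\phi_j(x):=q_j'\cdot x+r_j\,\chi\Big(\frac{\rho x}{r_j}\Big)\left[|q_j-q_j'|\,\sigma\Big(\frac{e_j\cdot x}{r_j}\Big)+\mathbf 1_{\{j=J\}}\right].
\]
Then $D\phi_j$ stays within $C\rho$ of $[q_j',q_j]$, and $|D^2\phi_j|\le C\rho/L$. On $B_{r_j}$ we have $\phi_j(x)=q_j\cdot x+r_j\mathbf 1_{\{j=J\}}$. Define
\[
\psi(x):=\max\left\{\phi_j(x)\,:\,j=0\text{ or }|x|\le4r_j/\rho\right\}.
\]
If $j\ge1$ and $2r_j/\rho\le|x|\le4r_j/\rho$, then $|x|\le r_i$ for $1\le i<j$, and so
\[
\phi_j(x)=q_j'\cdot x\le\max_{i<j}q_i\cdot x=\max_{i<j}\phi_i(x).
\]
Hence $\psi$ is continuous, and the smallest index $j$ attaining the maximum at $x$ satisfies $j=0$ or $|x|<2r_j/\rho$. For this index $\phi_j\le\psi$ on $B_{\Lambda L}(x)$. This gives~\eqref{e.gadget}, with $q_x=p$ if $j=0$ and otherwise with $q_x$ the point of $[q_j',q_j]$ closest to $D\phi_j(x)$. If $|x|\le10\Lambda L$, then $|x|\le10\Lambda\rho r_J$, so $j=J$ and $q_x=q$ because $\rho$ is small. Finally, $\psi$ is $C$-Lipschitz and equals $p\cdot x$ outside $B_{4r_1/\rho}$, which gives the bound on $\psi-p\cdot x$.
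\end{proof}

For compact $P\subseteq\cQ_2$, define
\[
\bad(P,L,\mu):=\P\left[h_L(q,x)>\mu\text{ for some }q\in P\text{ and }x\in B_L\right].
\]
Lemma~\ref{l.gadget} leads to a renormalization inequality of a type familiar from percolation: one bad box does no harm.

\begin{lemma}\label{l.repair}
There is $C_1$ such that the following holds for small $\rho$, $J\ge1$, $L\ge d$, $L'\ge(4/\rho)^{J+2}L$ and $D:=(L'/L)^{3d}$. For every compact $P_0\subseteq\cQ_2$,
\begin{equation}\label{e.union}
\bad(P_0,L',\mu+C_1\rho)\le D\,\bad(P_0,L,\mu).
\end{equation}
If $P$ and $P_1$ are compact and from each point of $P_0$ there is a chain in $P$ of length at most $J$ to a point of $P_1$, then
\begin{equation}\label{e.repair}
\bad(P_0,L',\mu+C_1\rho)\le D\big[\bad(P_0,L,\mu)\,\bad(P,L,\mu)+\bad(P_1,L,\mu)\big].
\end{equation}
\end{lemma}

\begin{proof}
Cover $B_{(\Lambda+1)L'}$ by $n\le C(L'/L)^d$ balls of radius $L$ with centers in $\Z^d$. Note that $n^2\le D$. Call a ball $P$-bad if $h_L(q,x)>\mu$ for some $q\in P$ and some $x$ in the ball. If no ball is $P_0$-bad, then~\eqref{e.two} gives $h_{L'}\le\mu+C\rho$ on $P_0\times B_{L'}$. This proves~\eqref{e.union}.

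Balls whose centers are more than $6\Lambda L$ apart depend on disjoint sets of Gaussians. Therefore, outside an event whose probability is at most the right side of~\eqref{e.repair}, no ball is $P_1$-bad, and no $P_0$-bad ball has its center farther than $6\Lambda L$ from that of a $P$-bad ball. Suppose that this holds and that some ball, with center $z$, is $P_0$-bad. Given $p\in P_0$, take $\psi$ from Lemma~\ref{l.gadget} and translate it to $z$. Then $h_L(q_x,x)\le\mu$ for all $x\in B_{(\Lambda+1)L'}$. Indeed, $q_x\in P_1$ if $|x-z|\le10\Lambda L$, and otherwise $x$ lies in a ball which is not $P$-bad. The reflection of Lemma~\ref{l.barrier}(ii), with $\tau=L$ and $T=L'$, yields $h_{L'}(p,\cdot)\le\mu+C\rho$ on $B_{L'}$.
\end{proof}

To iterate Lemma~\ref{l.repair} from $L$ to a given $L'$, we use numbers $K_k\ge2$ with $K_{k+1}\le K_k^2$. If $L'\ge K_0L$, there are scales
\begin{equation}\label{e.scales}
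L=s_0<s_1<\dots<s_n=L'\quad\text{with}\quad K_k\le s_{k+1}/s_k\le K_k^3 .
\end{equation}
Indeed, take $s_{k+1}=K_ks_k$ as long as $L'>K_k^3s_k$, and then $s_{k+1}=L'$.

\section{Homogenization away from the flat pieces}

Fix a compact convex set $Q\subseteq\cQ_2$, and write $M(L):=\max_Q\Hb_L$ and $m(L):=\min_Q\Hb_L$. The maximum can rise only if the minimum rises with it.

\begin{lemma}\label{l.max}
For large $L$ and all $L'\ge L$,
\[
M(L')\le\max\Big\{M(L),\ \max_{L\le\ell\le L'}m(\ell)\Big\}+6\gamma_L .
\]
\end{lemma}

\begin{proof}
Let $\mu$ be the maximum on the right, and let $K(\ell):=(4\log^2\ell)^3$.

Suppose first that $L'<K(L)L$, and put $T:=K(L)^2L$. For $\ell\in\{L,L'\}$ we cover $B_{\Lambda T}$ by $CK(L)^{2d}$ balls of radius $\ell$. By~\eqref{e.conc2} and~\eqref{e.two}, $|h_T(p,0)-\Hb_\ell(p)|\le2\gamma_L$ with probability at least $\frac12$. Hence $|\Hb_T-\Hb_\ell|\le3\gamma_L$, and so $|\Hb_{L'}-\Hb_L|\le6\gamma_L$.

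Otherwise, choose scales as in~\eqref{e.scales} with $K_k=K(s_k)$. Set
\[
\rho_k:=(\log s_k)^{-2},\qquad\nu_k:=\mu+\gamma_L+C_1\sum_{i<k}\rho_i,\qquad b_k:=\bad(Q,s_k,\nu_k).
\]
Since $\log s_k\ge\log L+k$, we have $\nu_k\le\mu+2\gamma_L$. Let $q_k$ minimize $\Hb_{s_k}$ on $Q$. By~\eqref{e.conc2}, $b_0\le\pi_{s_0}$ and $\bad(\{q_k\},s_k,\nu_k)\le\pi_{s_k}$. For $p\in Q$, the segment $[p,q_k]$ is a chain of length one in $Q$. Thus~\eqref{e.repair} gives
\[
b_{k+1}\le(\log s_k)^C\left(b_k^2+\pi_{s_k}\right).
\]
As $\log s_{k+1}\le\log s_k+C\log\log s_k$, induction yields $b_k\le\pi_{s_k}^{2/3}$ for all $k\le n$. In particular $b_n\le\frac12$, and so $M(L')\le\nu_n+\gamma_L\le\mu+3\gamma_L$.
\end{proof}

\begin{lemma}\label{l.osc}
Let $L$ be large, $L'\ge L$ and $\gamma:=6\gamma_L$. Then $\osc_Q\Hb_{L'}\le\osc_Q\Hb_L+4\gamma$. If $\osc_Q\Hb_{L'}>4\gamma$, then
\begin{equation}\label{e.nested}
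m(L)-\gamma\le\Hb_{L'}\le M(L)+\gamma\quad\text{on }Q.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $M-m\ge2\gamma$ on $[\ell,L']$, where $\ell\ge L$. Let $M^*$ be the maximum of $M$ on this interval. Lemma~\ref{l.max} gives $M^*\le\max\{M(\ell),M^*-2\gamma\}+\gamma$, so $M(L')\le M(\ell)+\gamma$. By reflection, $m(L')\ge m(\ell)-\gamma$.

If we can take $\ell=L$, both assertions follow. If not, then either $M(L')-m(L')<2\gamma$, or by continuity we can take $\ell$ with $M(\ell)-m(\ell)=2\gamma$. In both cases $\osc_Q\Hb_{L'}\le4\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.regular}]
We use the existence of $\Hb$, which is proved in the next section. Take $L=1/\ep$ and $Q=B_r(p)$, and let $L'\to\infty$ in~\eqref{e.nested}. By~\eqref{e.lip}, $|\Hb_L(p)-\Hb(p)|\le\Lambda r+6\gamma_L$. Since $\Hb$ is $\Lambda$-Lipschitz, the hypothesis also implies $\gamma_L\le Cr$. Now apply~\eqref{e.conc2}.
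\end{proof}

Lemma~\ref{l.osc} also limits how often $\Hb_L$ can change on the flat pieces. Let $\delta$ be small, with $1/\delta$ an integer. Divide $\cQ_2$ into closed \emph{grid cubes} $Q$ of side $\delta$, and put
\[
\Phi(L):=\sum_Q\osc_Q\Hb_L,\qquad\text{so that}\quad0\le\Phi\le C\delta^{1-d}.
\]

\begin{lemma}\label{l.Phi}
If $\gamma_L\le\delta^{d+1}$ and $L\le\ell\le L'$, then
\[
\max_{\cQ_1}|\Hb_\ell-\Hb_L|\le\Phi(L)-\Phi(L')+C\delta .
\]
\end{lemma}

\begin{proof}
There are $C\delta^{-d}$ grid cubes. By Lemma~\ref{l.osc}, every family $\mathcal G$ of them satisfies
\begin{equation}\label{e.family}
\sum_{Q\in\mathcal G}\Big(\osc_Q\Hb_L-\osc_Q\Hb_\ell\Big)\le\Phi(L)-\Phi(\ell)+C\delta\le\Phi(L)-\Phi(L')+C\delta .
\end{equation}
Starting at $p\in\cQ_1$, move parallel to a coordinate axis through a row of grid cubes. Stop at the first point $q$ which lies in a cube $Q$ of the row with $\osc_Q\Hb_\ell>24\gamma_L$. Along the way $\Hb_\ell$ varies by at most $C\gamma_L/\delta\le C\delta$. By~\eqref{e.cubes} and~\eqref{e.bounds}, we therefore stop before reaching $\partial\cQ_2$. Applying~\eqref{e.family} to the cubes already crossed, we get
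\[
|\Hb_L(p)-\Hb_L(q)|\le\Phi(L)-\Phi(L')+C\delta .
\]
Finally, \eqref{e.nested} and~\eqref{e.lip} give $|\Hb_\ell(q)-\Hb_L(q)|\le C\delta$.
\end{proof}

\section{Homogenization by induction}\label{s.induction}

\subsection{Induction proof}
We first prove Theorem~\ref{t.mean}. The one missing ingredient is a finite-scale form of~\eqref{e.wall}, which is Lemma~\ref{l.fill} below.

\begin{proof}[Proof of Theorem~\ref{t.mean}]
Let $\delta$ be as above and $\eta:=\delta^{d+1}$. Let $J\le C\delta^{-d}$ be the number of grid cubes in $\cQ_1$.

\smallskip

\emph{Step 1. A long range of scales without change.} For a large constant $C_3$, define
\[
\log L_0:=\delta^{-C_3},\qquad\log L_{n+1}:=(\log L_n)^8 .
\]
Since $0\le\Phi\le C\delta^{1-d}$, there is $0\le i<\delta^{-d}$ with $\Phi(L_{iJ})-\Phi(L_{(i+1)J})\le C\delta$. Write $\ell_n:=L_{iJ+n}$ and $f:=\Hb_{\ell_0}$. Then
\begin{equation}\label{e.size}
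\log\log\log\ell_1\le C\delta^{-2d},
\end{equation}
and Lemma~\ref{l.Phi} gives a constant $C_4$ such that
\begin{equation}\label{e.stable}
|\Hb_\ell-f|\le C_4\delta\quad\text{on $\cQ_1$, for all }\ell\in[\ell_0,\ell_J].
\end{equation}
Fix $p_0\in B_\Lambda$. In the next two steps we show that
\begin{equation}\label{e.goal}
\Hb_L(p_0)\le f(p_0)+C\delta\quad\text{for all }L\ge\ell_1 ,
\end{equation}
by an argument which also applies to the reflected problem.

\smallskip

\emph{Step 2. Removing the unprotected cubes.} Let $\mu:=f(p_0)+A\delta$, where the constant $A$ is chosen below. Let $\cP_0$ be the family of grid cubes $Q\subseteq\cQ_1$ with $\min_Qf\le\mu+C_4\delta$. Call a grid cube in $\cQ_1$ \emph{safe} if it contains a point $q$ with $H(q)+V_+\le\mu$. Safe cubes belong to $\cP_0$, by~\eqref{e.bounds}. By~\eqref{e.cubes}, the cubes which touch $\partial\cQ_1$ are not in $\cP_0$; in the reflected problem they are safe.

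Given a family $\cP$ and $Q\in\cP$, let $\cP[Q]$ be the smallest subfamily which contains $Q$ and contains every cube of $\cP$ meeting the convex hull of its union. It is obtained from $\{Q\}$ by adding such cubes one at a time. Define
\[
\cP_{n+1}:=\left\{Q\in\cP_n\,:\,\cP_n[Q]\text{ contains a safe cube}\right\}.
\]
These families decrease and contain all safe cubes, and $\cP_{J+1}=\cP_J$. Let $W_n$ be the union of the grid cubes in $\cQ_1$ which are not in $\cP_n$. We claim that, for $0\le n\le J$ and with $C_2$ from Lemma~\ref{l.fill},
\begin{equation}\label{e.claim}
\Hb_\ell\ge\mu-nC_2\eta\quad\text{on $W_n$, for all }\ell\in[\ell_n,\ell_J].
\end{equation}
For $n=0$ this follows from~\eqref{e.stable}. Assume it for some $n<J$. Let $Q\in\cP_n\setminus\cP_{n+1}$, and let $K$ be the convex hull of the union of $\cP_n[Q]$. Every cube of $\cP_n$ which meets $K$ belongs to $\cP_n[Q]$, so it is contained in $K$ and is not safe. Hence $H+V_+>\mu$ on $K$. No cube of $\cP_n[Q]$ touches $\partial\cQ_1$, so $K$ lies in the interior of $\cQ_1$. Each point of $\partial K$ thus belongs to a grid cube of $\cQ_1$ which is not contained in $K$, and such a cube cannot be in $\cP_n$. Therefore $\partial K\subseteq W_n$. Lemma~\ref{l.fill}, with $L=\ell_n$ and $L'=\ell\in[\ell_{n+1},\ell_J]$, gives $\Hb_\ell\ge\mu-(n+1)C_2\eta$ on $K\supseteq Q$. This proves~\eqref{e.claim}.

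Since $J\eta\le C\delta$, we can choose $A\le C$ so that $\mu-JC_2\eta>f(p_0)+C_4\delta$. Then~\eqref{e.stable} and~\eqref{e.claim} show that $p_0\notin W_J$. Thus $p_0$ belongs to the union $P$ of the cubes of $\cP_J$.

\smallskip

\emph{Step 3. The remaining cubes survive at all scales.} Let
\[
P_1:=\{q\in P:H(q)+V_+\le\mu\}.
\]
From each $p\in P$ there is a chain in $P$ of length at most $J':=2^dJ+1$ to a point of $P_1$. To see this, take $Q\in\cP_J$ containing $p$ and go through the cubes of $\cP_J[Q]$ in the order in which they were added. In each cube, join all the vertices to a point lying in the convex hull of $p$ and the vertices of the earlier cubes. One of the cubes is safe because $\cP_{J+1}=\cP_J$, and a last segment inside it reaches $P_1$.

Let $\rho_k:=\delta/(k+1)^2$ and $K_k:=(4/\rho_k)^{J'+2}$. If $C_3$ is large, then $\ell_1\ge K_0\ell_0$. So for $L\ge\ell_1$ we may choose scales $\ell_0=s_0<\dots<s_n=L$ as in~\eqref{e.scales}. Put
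\[
\nu_k:=\max\Big\{\mu,\max_Pf+\delta\Big\}+C_1\sum_{i<k}\rho_i\le f(p_0)+C\delta,\qquad b_k:=\bad(P,s_k,\nu_k).
\]
By~\eqref{e.bounds}, $\bad(P_1,s_k,\nu_k)=0$. Hence~\eqref{e.repair} gives $b_{k+1}\le K_k^{9d}b_k^2$, and therefore
\[
2^{-n}\log b_n\le\log b_0+9d\sum_{k\ge0}2^{-k-1}\log K_k\le-c\,\delta^{-C_3/4}+C\delta^{-d}\log\frac1\delta .
\]
Here we used $b_0\le\pi_{\ell_0}$, which follows from~\eqref{e.conc2}. If $C_3$ is large, then $b_n\le\frac12$. So $\Hb_L(p_0)\le\nu_n+\gamma_L$, which proves~\eqref{e.goal}.

\smallskip

\emph{Step 4. Conclusion.} By~\eqref{e.goal} and its reflection, $|\Hb_L-f|\le C\delta$ on $B_\Lambda$ for all $L\ge\ell_1$. As $\delta$ is arbitrary, $\Hb_L$ converges. By~\eqref{e.size}, $|\Hb_L-\Hb|\le C\delta$ on $B_\Lambda$ as soon as $\log\log\log L\ge C\delta^{-2d}$.
\end{proof}

\subsection{Filling a well}
We use a barrier shaped like a convex cone whose slopes lie on $\partial K$. At its tip we ask $V$ to be almost maximal. The barrier must also work at scales below $L$, where $\partial K$ need not be a wall. The point is that forcing it to work there costs only a factor $\exp(-(\log L)^3)$ in probability.

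\begin{lemma}\label{l.fill}
There is $C_2$ such that the following holds. Let $\eta$ be small, $\log L\ge\eta^{-C_2}$ and $\log L'\ge(\log L)^8$. Let $K\subseteq\cQ_2$ be compact and convex, and assume that
\[
H+V_+\ge\mu\ \text{ on }K,\qquad\Hb_\ell\ge\mu\ \text{ on $\partial K$ for all }\ell\in[L,L'].
\]
Then $\Hb_{L'}\ge\mu-C_2\eta$ on $K$.
\end{lemma}

\begin{proof}
\emph{Step 1. The barrier.} Fix $p\in K$. Let $r_0:=\eta^{-3}$, $\langle x\rangle:=(r_0^2+|x|^2)^{1/2}$ and
\[
\psi(x):=\max_{q\in K}\Big(q\cdot x-\frac\eta2\langle x\rangle|q|^2\Big).
\]
The maximizer $q_x$ is the projection of $x/(\eta\langle x\rangle)$ onto $K$. Thus $q_x\in\partial K$ for $|x|\ge r_0$. Also $|D\psi(x)-q_x|\le C\eta$ and $|Dq_x|\le C/(\eta\langle x\rangle)$. Let $\tau(x)$ be the largest power of $2$ not exceeding $\eta^2\langle x\rangle$, so that $\tau(x)\ge1/(2\eta)$. Then
\[
\psi(y)\le\psi(x)+q_x\cdot(y-x)+C\eta\,\tau(x)\quad\text{for }y\in B_{\Lambda\tau(x)}(x).
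\]
Moreover, $\psi(0)\le0$ and $\psi(x)\ge p\cdot x-C\eta\langle x\rangle$. By Lemma~\ref{l.barrier}(ii), we have $h_{L'}(p,0)\ge\mu-C\eta$ provided that
\begin{equation}\label{e.event}
h_{\tau(x)}(q_x,x)\ge\mu-C\eta\quad\text{for all }x\in B_{\Lambda L'}.
\end{equation}

\emph{Step 2. The probability of~\eqref{e.event}.} For $|x|\le r_0$, the inequality in~\eqref{e.event} follows from~\eqref{e.bounds} if $F(\xi_z)\ge V_+-\eta$ for all $z\in B_{3r_0}$. By~\eqref{e.tail}, this has probability at least $\exp(-\eta^{-C})$.

Now let $|x|>r_0$. For each dyadic $\tau\in[1/(2\eta),L']$, the set $\{\tau(x)=\tau\}$ is contained in $B_{2\tau/\eta^2}$. By~\eqref{e.lip}, it suffices to impose, for each such $\tau$, at most $C\eta^{-4d}$ events
\begin{equation}\label{e.small}
\{h_\tau(q,y)\ge\mu-C\eta\},\qquad q\in\partial K,\ y\in\Z^d .
\end{equation}
If $\tau\ge L$, each of these fails with probability at most $C\exp(-c\eta\sqrt{\log\tau})$, by~\eqref{e.conc}. When $C_2$ is large, all those with $\tau\ge L$ therefore hold together with probability at least $\frac12$.

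If $\tau<L$, put $T:=L/\eta\in[L,L']$. By~\eqref{e.conc}, $h_T(q,0)\ge\mu-\eta$ with probability at least $\frac12$. In that case~\eqref{e.two} and~\eqref{e.lip} provide $y\in\Z^d\cap B_{2\Lambda T}$ with $h_\tau(q,y)\ge\mu-C\eta$. By stationarity, each event~\eqref{e.small} has probability at least $cT^{-d}\ge L^{-2d}$. There are at most $C\log L$ such values of $\tau$.

All the events considered are increasing in the independent variables $\xi_z$. By Harris' inequality~\cite{H}, the probability of their intersection is at least the product of their probabilities. Hence
\[
\P\left[h_{L'}(p,0)\ge\mu-C\eta\right]\ge\exp\left(-\eta^{-C}(\log L)^2\right)\ge\exp\left(-(\log L)^3\right).
\]

\emph{Step 3.} By~\eqref{e.conc}, the probability that $h_{L'}(p,0)>\Hb_{L'}(p)+\eta$ is at most $C\exp(-c\eta(\log L)^4)$. This is smaller than the lower bound just obtained. Therefore $\Hb_{L'}(p)+\eta\ge\mu-C\eta$.
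\end{proof}

\begin{corollary}\label{c.wall}
Inequality~\eqref{e.wall} holds for every compact convex $K\subseteq\R^d$.
\end{corollary}

\begin{proof}
Increase $\Lambda$ so that $K\subseteq B_\Lambda$. In Lemma~\ref{l.fill}, take $\mu$ to be the right side of~\eqref{e.wall} minus $\eta$. Send $L'\to\infty$ with $L$ large, and then send $\eta\to0$.
\end{proof}

\section{An example with triple logarithmic rate}

\begin{proof}[Proof of Theorem~\ref{t.sharp}]
\emph{Step 1. The example.} Let $N$ be a large integer and $w:=1/(10N)$. For $i\in\Z$, let $v_i:=(\cos\frac{i\pi}4,\sin\frac{i\pi}4,0,\dots,0)$; these are the vertices of a regular octagon. For $0\le k\le N$, put $r_k:=1+k/N$ and
\[
\Gamma_k:=r_k\big([v_{2k},v_{2k+1}]\cup[v_{2k+1},v_{2k+2}]\cup[v_{2k+2},v_{2k+3}]\big).
\]
These arcs have the following properties.
\begin{itemize}
\item[(a)] $\dist(0,\conv\Gamma_k)\ge\cos\frac{3\pi}8$, and $\dist(\Gamma_j,\conv\Gamma_k)\ge N^{-1}\cos\frac\pi8\ge2w$ for $j>k$. The second bound holds because $\Gamma_j$ lies on the boundary of a larger concentric octagon.
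\item[(b)] For $k\ge1$, the endpoint $r_{k-1}v_{2k+1}$ of $\Gamma_{k-1}$ lies in $\conv\Gamma_k$, because $r_{k-1}/r_k\ge\frac12>\tan\frac\pi8$.
\item[(c)] For $k\ge1$, the origin lies between the vertices $r_{k-1}v_{2k-2}$ of $\Gamma_{k-1}$ and $r_kv_{2k+2}$ of $\Gamma_k$.
\end{itemize}
Let $\Gamma:=\bigcup_k\Gamma_k$ and
\[
H(p):=\min\{\dist(p,\Gamma),\ |p|-w\}.
\]
Then $H=0$ on $\Gamma$ and $H(0)=-w$. Let $\kappa:=30000d$, define $t$ by $\P[\xi_0>t]=w^\kappa$, and set
\[
F(s):=w\min\{1,(s-t)_+\}.
\]
Then $V_-=0$ and $V_+=w$. For large $N$ we have $\P[F(\xi_0)=w]\ge w^{2\kappa}$ and $\P[F(\xi_0)=0]\ge\frac12$. Hence \eqref{e.H}--\eqref{e.tail} hold with $\Lambda=2\kappa$ and any admissible $\varphi$.

\smallskip

\emph{Step 2. All the wells are eventually filled.} We show by induction on $k$ that $\Hb\ge w$ on $K_k:=\conv\Gamma_k+B_w$. By (a), $|p|\ge2w$ on $K_k$, so $H+V_+\ge w$ there. Let $p\in\partial K_k$. By (a), $\dist(p,\Gamma_j)\ge w$ for all $j\ge k$. So either $\Hb(p)\ge H(p)\ge w$, or $p\in K_j$ for some $j<k$. Thus $\Hb\ge w$ on $\partial K_k$, and Corollary~\ref{c.wall} completes the induction. In particular,
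\begin{equation}\label{e.filled}
\Hb\ge w\quad\text{on }\Gamma_N .
\end{equation}

\emph{Step 3. Each well protects the next.} For $j\ge1$, let
\[
\rho_j:=\frac{w^2}{j^2},\qquad L_1:=d,\qquad L_{j+1}:=\Big(\frac4{\rho_j}\Big)^{10}L_j,\qquad\nu_j:=C_1\sum_{i<j}\rho_i\le\frac w4 .
\]
Put $a_k(j):=\bad(\Gamma_k,L_j,\nu_j)$ and $D_j:=(j/w)^{90d}\ge(L_{j+1}/L_j)^{3d}$. Note that $D_{j+1}\le D_j^{3/2}$, and that $D_i\le D_j^2$ if $i\le j^2$. By~\eqref{e.bounds}, $a_k(1)\le Cw^\kappa$.

Let $k\ge1$. From any point of $\Gamma_k$, four segments reach all the vertices of $\Gamma_k$. By (b), three more reach the vertices of $\Gamma_{k-1}$. By (c), a degenerate segment then reaches $0$. This is a chain of length at most $8$ in $\Gamma_k\cup\Gamma_{k-1}\cup\{0\}$. The slope $0$ is never bad, since $H(0)+V_+=0$. So Lemma~\ref{l.repair} gives
\begin{align}
a_k(j+1)&\le D_j\,a_k(j)&&\text{for }k\ge0,\label{e.rec1}\\
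a_k(j+1)&\le D_j\,a_k(j)\big(a_k(j)+a_{k-1}(j)\big)&&\text{for }k\ge1.\label{e.rec2}
\end{align}
Let $n_k:=20\cdot5^{2^k}$, so that $n_0=100$ and $n_k=n_{k-1}^2/20$. We claim that
\begin{equation}\label{e.ind}
a_k(j)\le D_j^{-10}\ \text{ for }j\le2n_k,\qquad a_k(j)\le D_j^{-n_k}\ \text{ for }n_k\le j\le2n_k .
\end{equation}
For $k=0$ and $j\le200$, \eqref{e.rec1} gives $a_0(j)\le Cw^\kappa D_{200}^{200}\le D_{200}^{-100}$, since $D_{200}\le w^{-91d}$ for large $N$.

Assume~\eqref{e.ind} for $k-1$, and write $n:=n_{k-1}$. Starting from $a_k(1)\le D_1^{-10}$, induction on $j$ in~\eqref{e.rec2} gives
\[
a_k(j+1)\le D_j^{-8}a_k(j)\le D_{j+1}^{-10}\quad\text{for }j<2n .
\]
Consequently, $a_k(j)\le D_{n/2}^{-4n}\le D_j^{-n}$ for $n\le j\le2n$. In this range~\eqref{e.rec2} improves to $a_k(j+1)\le D_n^{-n/2}a_k(j)$. Hence $a_k(2n)\le D_n^{-n^2/2}$. Finally, for $2n\le j\le2n_k$ we have $D_j\le D_n^2$, and~\eqref{e.rec1} yields
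\[
a_k(j)\le D_n^{-n^2/2+4n_k}=D_n^{-6n_k}\le D_j^{-n_k}.
\]
Since $n_k\ge2n$, this proves~\eqref{e.ind}.

\smallskip

\emph{Step 4. Conclusion.} Given a small $\ep$, let $N$ be the least integer with $n_N\ge|\log\ep|$. Then $w\ge c/\log\log\log(1/\ep)$. Choose $j$ with $L_j\le1/\ep<L_{j+1}$. We have $j\ge2$, and $j\le2n_N$ because $L_j\ge e^{j-1}$. By~\eqref{e.union} and~\eqref{e.ind},
\[
\bad(\Gamma_N,1/\ep,w/4)\le D_{j-1}D_j\,a_N(j-1)\le\tfrac12 .
\]
So for $p\in\Gamma_N$ and $g(x)=p\cdot x$, we have $u^\ep(0,1,g)\ge-w/4$ with probability at least $\frac12$. On the other hand, $u(0,1,g)=-\Hb(p)\le-w$ by~\eqref{e.filled}.
\end{proof}

\appendix

\section{Auxiliary lemmas}

\subsection{Concentration}
The argument is a Gaussian form of Talagrand's $L^1$--$L^2$ inequality~\cite{Ta,CEL}. Influences are made small by averaging over translations, an idea of Benjamini, Kalai and Schramm~\cite{BKS} which was applied to convex Hamilton-Jacobi equations by Matic and Nolen~\cite{MN}.

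\begin{proof}[Proof of Lemma~\ref{l.conc}]
Let $n:=\lceil\sqrt L\,\rceil$ and
\[
X:=n^{-d}\sum_{y\in\{1,\dots,n\}^d}h_L(p,y).
\]
By~\eqref{e.lip}, $|X-h_L(p,0)|\le CL^{-1/2}$. Each $h_L(p,y)$ is a nondecreasing Lipschitz function of finitely many $\xi_z$, and raising all of them by $t$ raises it by at most $\Lambda t$. Together with stationarity, this gives, for $\partial_z:=\partial/\partial\xi_z$,
\[
\partial_zX\ge0,\qquad\sum_z\partial_zX\le\Lambda,\qquad\E[\partial_zX]\le\Lambda n^{-d}.
\]
Let $Y:=(X-t)_+$, and let $S_r$ be the Ornstein-Uhlenbeck semigroup. Nelson's hypercontractive inequality~\cite{N} states that $\|S_rZ\|_2\le\|Z\|_{1+e^{-2r}}$. Since $0\le\partial_zY\le\Lambda\mathbf 1_{\{X>t\}}$, it implies
\[
\|S_r\partial_zY\|_2^2\le C\,\E[\partial_zY]^{1+\tanh r}\le C\,\E[\partial_zY]\,n^{-d\tanh r}.
\]
Therefore
\[
\Var Y=2\int_0^\infty e^{-2r}\sum_z\|S_r\partial_zY\|_2^2\,dr\le\frac{C\,\P[X>t]}{\log L}.
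\]
If $t$ is at least a median of $X$, then $\Var Y\ge\frac12\E[Y^2]\ge\frac12s^2\,\P[X>t+s]$. Taking $s=C/\sqrt{\log L}$, we obtain $\P[X>t+s]\le\frac12\P[X>t]$. Iterating this, and its reflection, gives exponential tails at scale $(\log L)^{-1/2}$ about the median, and hence about the mean. This proves~\eqref{e.conc}. For~\eqref{e.conc2}, use~\eqref{e.lip} and a union bound over $C\gamma_L^{-2d}$ pairs $(p,x)$ with $x\in\Z^d$.
\end{proof}

\subsection{From linear to general initial data}

\begin{proof}[Proof of Theorem~\ref{t.main}]
By~\eqref{e.bounds} and~\eqref{e.lip}, $\Hb$ is $\Lambda$-Lipschitz and $H+V_-\le\Hb\le H+V_+$. Let $k$ be large, $\tau:=2^k/k$ and $\alpha_k:=C(\log\log k)^{-1/(2d)}$. By Theorem~\ref{t.mean} and~\eqref{e.conc2}, with probability at least $1-Ck^d\exp(-ck^{1/4})$,
\begin{equation}\label{e.good}
|h_\tau(q,x)-\Hb(q)|\le\alpha_k\quad\text{for all }|q|\le\Lambda,\ |x|\le(\Lambda+1)2^{k+1}.
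\end{equation}
Assume~\eqref{e.good}, and let $2^{-k-1}\le\ep\le2^{-k}$. The solution $u=u(\cdot,\cdot,g)$ satisfies $|Du|\le\Lambda$ and $|u_t|\le C$. With $\theta:=k^{-1/2}$, set
\[
u_\theta(x,t):=\inf_{y\in\R^d,\,s\ge0}\Big(u(y,s)+\frac{|x-y|^2+|t-s|^2}{2\theta}\Big),
\]
so that $|u_\theta-u|\le C\theta$. If $t\ge C\theta$, the infimum is attained with $s>0$, and $(q,q_0):=(x-y,t-s)/\theta$ is a subgradient of $u$ at $(y,s)$. Hence $|q|\le\Lambda$ and $q_0+\Hb(q)\ge0$. Moreover,
\[
u_\theta(x',t')\le u_\theta(x,t)+q\cdot(x'-x)+q_0(t'-t)+\frac{|x'-x|^2+|t'-t|^2}{2\theta}.
\]
Since $\ep\tau/\theta\le\theta$, it follows from~\eqref{e.good} that
\[
\Psi(x,t):=\ep^{-1}u_\theta(\ep x,\ep t)+(\alpha_k+C\theta)t
\]
satisfies the hypothesis of Lemma~\ref{l.barrier}(i), with $\tau_0=\tau$ and $\tau_1=C\theta/\ep$, whenever $|x_0|,T\le1/\ep$. Apply the lemma to $U(x,t)=\ep^{-1}u^\ep(\ep x,\ep t,g)$, and note that $|u^\ep-u|\le C\theta$ for $t\le C\theta$. We obtain $u^\ep\le u+C\alpha_k$ on $B_1\times[0,1]$. The opposite inequality follows by reflection. Summing the exceptional probabilities over all $k$ with $2^{-k-1}\le\ep_1$ completes the proof.
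\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} M.~Aizenman and J.~L. Lebowitz. Metastability effects in bootstrap percolation. \emph{J. Phys. A}, 21:3801--3813, 1988.

\bibitem{AC} S.~Armstrong and P.~Cardaliaguet. Stochastic homogenization of quasilinear Hamilton-Jacobi equations and geometric motions. \emph{J. Eur. Math. Soc.}, 20:797--864, 2018.

\bibitem{ACS} S.~N. Armstrong, P.~Cardaliaguet, and P.~E. Souganidis. Error estimates and convergence rates for the stochastic homogenization of Hamilton-Jacobi equations. \emph{J. Amer. Math. Soc.}, 27:479--540, 2014.

\bibitem{ATY1} S.~N. Armstrong, H.~V. Tran, and Y.~Yu. Stochastic homogenization of a nonconvex Hamilton-Jacobi equation. \emph{Calc. Var. Partial Differential Equations}, 54:1507--1524, 2015.

\bibitem{ATY2} S.~N. Armstrong, H.~V. Tran, and Y.~Yu. Stochastic homogenization of nonconvex Hamilton-Jacobi equations in one space dimension. \emph{J. Differential Equations}, 261:2702--2737, 2016.

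\bibitem{BKS} I.~Benjamini, G.~Kalai, and O.~Schramm. First passage percolation has sublinear distance variance. \emph{Ann. Probab.}, 31:1970--1978, 2003.

\bibitem{CDI} I.~Capuzzo-Dolcetta and H.~Ishii. On the rate of convergence in homogenization of Hamilton-Jacobi equations. \emph{Indiana Univ. Math. J.}, 50:1113--1129, 2001.

\bibitem{CEL} D.~Cordero-Erausquin and M.~Ledoux. Hypercontractive measures, Talagrand's inequality, and influences. In \emph{Geometric aspects of functional analysis}, Lecture Notes in Math. 2050, pages 169--189. Springer, 2012.

\bibitem{DSZ} A.~Davini, R.~Saona, and B.~Ziliotto. Stochastic homogenization of HJ equations: a differential game approach. Preprint, 2024.

\bibitem{FS} W.~M. Feldman and P.~E. Souganidis. Homogenization and non-homogenization of certain non-convex Hamilton-Jacobi equations. \emph{J. Math. Pures Appl.}, 108:751--782, 2017.

\bibitem{G1} H.~Gao. Random homogenization of coercive Hamilton-Jacobi equations in 1d. \emph{Calc. Var. Partial Differential Equations}, 55:Art.~30, 2016.

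\bibitem{G2} H.~Gao. Stochastic homogenization of certain nonconvex Hamilton-Jacobi equations. arXiv:1803.08633.

\bibitem{H} T.~E. Harris. A lower bound for the critical probability in a certain percolation process. \emph{Proc. Cambridge Philos. Soc.}, 56:13--20, 1960.

\bibitem{MN} I.~Matic and J.~Nolen. A sublinear variance bound for solutions of a random Hamilton-Jacobi equation. \emph{J. Stat. Phys.}, 149:342--361, 2012.

\bibitem{N} E.~Nelson. The free Markoff field. \emph{J. Funct. Anal.}, 12:211--227, 1973.

\bibitem{QTY} J.~Qian, H.~V. Tran, and Y.~Yu. Min-max formulas and other properties of certain classes of nonconvex effective Hamiltonians. \emph{Math. Ann.}, 372:91--123, 2018.

\bibitem{RT} F.~Rezakhanlou and J.~E. Tarver. Homogenization for stochastic Hamilton-Jacobi equations. \emph{Arch. Ration. Mech. Anal.}, 151:277--309, 2000.

\bibitem{S} P.~E. Souganidis. Stochastic homogenization of Hamilton-Jacobi equations and some applications. \emph{Asymptot. Anal.}, 20:1--11, 1999.

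\bibitem{Ta} M.~Talagrand. On Russo's approximate zero-one law. \emph{Ann. Probab.}, 22:1576--1587, 1994.

\bibitem{T} H.~V. Tran. \emph{Hamilton-Jacobi equations: theory and applications}. Graduate Studies in Mathematics 213. American Mathematical Society, 2021.

\bibitem{Z} B.~Ziliotto. Stochastic homogenization of nonconvex Hamilton-Jacobi equations: a counterexample. \emph{Comm. Pure Appl. Math.}, 70:1798--1809, 2017.

\end{thebibliography}

\end{document}
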